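\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\VN}{\mathrm{VN}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Convergence to the initial data on free group algebras]
{Pointwise convergence to integrable initial data for the Poisson semigroup on free group algebras}
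\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Poisson semigroup $\lambda_g\mapsto e^{-t|g|}\lambda_g$ on the von Neumann algebra of a free group satisfies a maximal inequality of weak type $(1,1)$, with a constant independent of the rank. Consequently, it converges bilaterally almost uniformly to every initial datum in $L^1$. This solves a problem stated by Conde-Alonso, Gonz\'alez-P\'erez and Parcet; the largest Orlicz class known before was $L\log^2L$. We obtain the same conclusions for Riesz means of order $\alpha>4$ of the Fourier series. The results follow from a general criterion, which also covers all countable groups acting on trees and the free Ornstein--Uhlenbeck semigroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cM$ be a von Neumann algebra with separable predual and a normal faithful tracial state $\tau$, and let $L^p=L^p(\cM,\tau)$. A family $\{P_t\}_{t>0}$ of normal maps on $\cM$ is a \textit{\textbf{symmetric Markov semigroup}} if it has the following properties:
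\begin{enumerate}
\item Markov: each $P_t$ is completely positive and $P_t1=1$.
\item Symmetry: $\tau(xP_ty)=\tau((P_tx)y)$ for $x,y\in\cM$.
\item Semigroup: $P_{s+t}=P_sP_t$, and $P_tx\to x$ in $L^2$ as $t\to0$.
\end{enumerate}
Such maps extend to contractions on every $L^p$. On $L^2$ we have $P_t=e^{-t\cL}$ with $\cL$ self-adjoint and nonnegative, so that $u_t=P_tf$ is the semigroup solution of
\begin{equation}\label{Cauchy}
\frac{d}{dt}u_t+\cL u_t=0\quad(t>0),\qquad u_0=f.
\end{equation}

Our main example comes from the free group $\bF_d$ on $d$ generators, $2\le d\le\infty$. Its von Neumann algebra $\VN(\bF_d)$ is generated by the left translations $\lambda_g$ on $\ell^2(\bF_d)$, which form an orthonormal basis of $L^2$. Each $f\in L^1$ has Fourier coefficients $\hat f(g)=\tau(\lambda_g^*f)$. With $|g|$ the word length, Haagerup's \textit{\textbf{free Poisson semigroup}} \cite{Haa} is
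\[
P_tf\sim\sum_{g\in\bF_d}e^{-t|g|}\hat f(g)\lambda_g .
\]
For one generator this is the Poisson integral on the circle, and $P_tf\to f$ almost everywhere for all $f\in L^1$ by Fatou's theorem. The purpose of this paper is to prove the corresponding statement for every $d$. Since $\cM$ has no points, convergence is understood in the following standard sense, modelled on Egorov's theorem. We write $e^\perp=1-e$ for a projection $e$.

\begin{definition}
Let $f_t,f\in L^1$. Then $f_t\to f$ \textit{\textbf{bilaterally almost uniformly}} (b.a.u.) if for each $\varepsilon>0$ there is a projection $e\in\cM$ with $\tau(e^\perp)\le\varepsilon$ and $\|e(f_t-f)e\|_\infty\to0$.

A family $\{S_t\}$ of operators on $L^1$ is of \textit{\textbf{weak type}} $(1,1)$ with constant $K$ if for all $f\in L^1$ and $\sigma>0$ there is a projection $e\in\cM$ with
\[
\sup_t\|e(S_tf)e\|_\infty\le\sigma,\qquad \tau(e^\perp)\le K\|f\|_1/\sigma .
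\]
\end{definition}

\begin{theorem}\label{T-free}
Let $2\le d\le\infty$ and $\cM=\VN(\bF_d)$.
\begin{enumerate}
\item The free Poisson semigroup is of weak type $(1,1)$ with an absolute constant.
\item For every $f\in L^1$ we have $P_tf\to f$ b.a.u.\ as $t\to0$.
\item For $\alpha>4$, the Riesz means
\[
f\mapsto\sum_{|g|<r}\Big(1-\frac{|g|}{r}\Big)^{\alpha}\hat f(g)\lambda_g,\qquad r>0,
\]
are of weak type $(1,1)$ with a constant depending only on $\alpha$. For every $f\in L^1$ they converge to $f$ b.a.u.\ as $r\to\infty$.
\end{enumerate}
\end{theorem}

The proof uses only a few properties of the semigroup, which we now isolate. A \textit{\textbf{row}} is an element $\xi=(\xi_k)$ of the Hilbert space $\cH=\ell^2(I;L^2)$, where $I$ is a countable set. The algebra $\cM$ acts on rows by left multiplication. We put
\[
[\xi,\zeta]=\sum_k\xi_k\zeta_k^*\in L^1,\qquad [\xi]=[\xi,\xi]\ge0 ,
\]
so that $\|\xi\|_2^2=\tau([\xi])$. In particular, $[x]=xx^*$ for $x\in L^2$. Let $\cD\subset L^2$ be the domain of $\cL^{1/2}$, with the graph norm.

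\begin{assumption}\label{A}
There are a linear map $\partial:\cD\to\cH$ with $\|\partial x\|_2=\|\cL^{1/2}x\|_2$, and a strongly continuous semigroup $\{T_t\}$ of self-adjoint contractions on $\cH$, with the following properties.
\begin{itemize}
\item[(i)] (bounded eigenvectors) The eigenvectors of $\cL$ that lie in $\cM$ span a dense subspace of $L^2$.
\item[(ii)] (domination) For $\xi\in\cH$, $x\in\cD$ and $t>0$,
\[
[T_t\xi]\le P_t[\xi],\qquad [\partial P_tx]\le e^{-2t}[T_t\partial x].
\]
\item[(iii)] (product formula) For $x\in\cD$ and $t>0$,
\[
P_t[x]=[P_tx]+(1-e^{-2t})[T_t\partial x].
\]
\end{itemize}
\end{assumption}

Condition (iii) writes a positive solution of \eqref{Cauchy} as a sum of squares of solutions of linear self-adjoint equations. This is what makes Hilbert space methods available for $L^1$ data.

\begin{theorem}\label{T-main}
Let $\{P_t\}$ be a symmetric Markov semigroup satisfying Assumption~\ref{A}. Let $\mu$ be a complex measure on $\mathbb R$ with
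\[
\|\mu\|_{*}:=\int_{\mathbb R}(1+|\omega|)^4\,d|\mu|(\omega)<\infty,
\quad\text{and put}\quad
m(y)=\int_{\mathbb R}e^{-(1+i\omega)y}\,d\mu(\omega),\quad y\ge0 .
\]
Then the operators $m(t\cL)$ are bounded on $L^1$, and:
\begin{enumerate}
\item The family $\{m(t\cL)\}_{t>0}$ is of weak type $(1,1)$ with constant $C\|\mu\|_*$, where $C$ is absolute.
\item For every $f\in L^1$ we have $m(t\cL)f\to m(0)f$ b.a.u.\ as $t\to0$.
\end{enumerate}
In particular, taking $\mu=\delta_0$, both statements hold for $\{P_t\}$.
\end{theorem}

\subsection{Prior work, motivation and new contribution}
Yeadon \cite{Yea} proved the weak type $(1,1)$ inequality for noncommutative ergodic means. Junge and Xu \cite{JX} extended Stein's maximal theorem \cite{Ste} to symmetric Markov semigroups on von Neumann algebras. They deduced that the free Poisson semigroup converges b.a.u.\ to data in $L^p$ for $1<p<\infty$. To our knowledge, the closest results since then are the following.
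\begin{itemize}
\item[-] Extrapolation from $p>1$ gives convergence for data in $L\log^2L$; see Hu \cite{Hu}.
\item[-] Conde-Alonso, Gonz\'alez-P\'erez and Parcet \cite{CGP} state the open problem of finding the largest class in $L^1(\VN(\bF_2))$ on which the free Poisson semigroup converges to the initial data. They add to $L\log^2L$ the elements of $L^1$ spanned by words without sign changes.
\item[-] Hong, Wang and Wang \cite{HWW} treat summation methods on many group algebras. On free and hyperbolic groups their results concern $p>1$.
\item[-] The endpoint $p=1$ is known on quantum tori \cite{CXY}, where one can transfer the Euclidean theory.
\end{itemize}
Symmetry and positivity alone do not give an $L^1$ theorem, as Ornstein showed for powers of a self-adjoint Markov operator \cite{Orn}. His construction was adapted by Tao \cite{Tao} to radial averages in measure-preserving actions of $\bF_2$, and by Bowen and Burton \cite{BB} to actions of $\mathrm{PSL}_2(\mathbb R)$.

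Theorem~\ref{T-free} shows that the class sought in \cite{CGP} is all of $L^1$. Besides free groups, we verify Assumption~\ref{A} for
\begin{enumerate}
\item the length function of any action of a countable group on a countable tree, which includes amalgamated free products and HNN extensions (Examples~\ref{E-tree} and~\ref{E-amalgam});
\item the free Ornstein--Uhlenbeck semigroup in finitely or infinitely many variables (Example~\ref{E-OU}).
\end{enumerate}
We do not claim that the range $\alpha>4$ in Theorem~\ref{T-free}(3) is optimal.

\subsection{Proof techniques and novelties}
Our proof resembles in outline the method of Bhimani, Biswas and Dalai \cite{BBD} for heat equations on metric measure spaces, which develops that of Hartzstein, Torrea and Viviani \cite{HTV}. The core of that method is a time-space maximal inequality. The solution is bounded by Hardy--Littlewood averages plus a remainder that does not depend on time, and a weight is then built to control the terms. We prove an operator inequality of the same shape,
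\begin{equation}\label{shape}
P_tf\le 3+4\cA_{t/2}f+Z\quad\text{for all }t>0,
\qquad\text{where}\quad \cA_tf=\frac1t\int_0^tP_sf\,ds .
\end{equation}
Here $f\ge0$, and the ergodic means replace the Hardy--Littlewood averages. In \cite{BBD} the inequality is obtained by cutting the heat kernel into annuli. No kernel is available here, and we proceed as follows.
\begin{itemize}
\item We restart the equation at a time $s\approx t/3$ and apply the product formula to the square root $\eta_s=(1+P_sf)^{1/2}$. The resulting rows are holomorphic in time. The mean value property then does the work of a Harnack inequality and gives \eqref{shape} (Proposition~\ref{P-ts}).
\item We do not estimate $\tau(Z)$. Instead we show $\tau(W^{-\delta}Z)\le C\|f\|_1$ for an operator weight $W$ of class $A_1$ that is large where the solution is large. The input is the dissipation of the concave functional $\tau((1+P_sf)^{1-\beta})$ (Lemma~\ref{L-diss}).
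\item The weight is built from the very maximal inequality that we want to prove (Proposition~\ref{P-weight}). The unknown constant comes back with a small coefficient and is absorbed.
\end{itemize}
Several ingredients are classical. Comparing a semigroup with its ergodic means, differentiating powers of the solution, and reaching complex times by interpolation all go back to Stein \cite{Ste}. The weight comes from Rubio de Francia's iteration \cite{RdF}. Weighted $L^2$ estimates for commutative semigroups are studied in \cite{DKP}. The kernel identity on trees used in Section~\ref{S-ex} underlies the work of Pytlik and Szwarc \cite{PS}, and the boundedness of the individual radial multipliers on free groups is known \cite{HSS,MdlS}.

Section~\ref{S-pre} contains the quoted results and the construction of the weight. Theorem~\ref{T-main} is proved in Section~\ref{S-proof}. In Section~\ref{S-ex} we treat the examples and deduce Theorem~\ref{T-free}.

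\section{Preliminaries}\label{S-pre}

\subsection{Notations and definitions}
Assumption~\ref{A} is in force throughout Sections~\ref{S-pre} and~\ref{S-proof}. The letter $C$ denotes absolute constants, $\cM_+$ is the positive cone, and $\Re x=(x+x^*)/2$. For projections, $\tau((\bigwedge_j e_j)^\perp)\le\sum_j\tau(e_j^\perp)$. Inversion reverses the order of positive invertible operators. For $0<\delta\le1$ the function $y^\delta$ is operator monotone and operator concave. Hence, by the Jensen and Schwarz inequalities \cite{Cho},
\[
P_t(a^\delta)\le(P_ta)^\delta\quad(a\in\cM_+),\qquad [P_tx]\le P_t[x]\quad(x\in L^2).
\]

The form $[\cdot,\cdot]$ is positive and sesquilinear, and $\|[\xi,\zeta]\|_1\le\|\xi\|_2\|\zeta\|_2$. Therefore, for $|c|\le1$ and any probability measure $\pi$,
\begin{equation}\label{rows}
[\xi+\zeta]\le2[\xi]+2[\zeta],\qquad
2\Re\big(c[\xi,\zeta]\big)\le[\xi]+[\zeta],\qquad
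\Big[\int\xi\,d\pi\Big]\le\int[\xi]\,d\pi .
\end{equation}

We record two consequences of Assumption~\ref{A}. Since $2te^{-2t}\le1-e^{-2t}$, conditions (ii) and (iii) give
\begin{equation}\label{revP}
2t\,[\partial P_tx]\le P_t[x]-[P_tx],\qquad x\in\cD .
\end{equation}
Next, the spectral theorem defines contractions $P_z$ on $L^2$ and $T_z$ on $\cH$ for $\Re z>0$. For $x\in\cM\cap\cD$ we have
\begin{equation}\label{complex}
P_z[x]=[P_zx,P_{\bar z}x]+(1-e^{-2z})[T_z\partial x,T_{\bar z}\partial x],
\end{equation}
because both sides are holomorphic with values in $L^1$ and agree for $z>0$.

Let $t=\Re z$. From $1-e^{-2z}=2z\int_0^1e^{-2z\rho}d\rho$ we get
\begin{equation}\label{theta}
|1-e^{-2z}|\le\frac{|z|}{t}(1-e^{-2t})\le2|z| .
\end{equation}
Thus \eqref{complex} and (iii) give $\|P_z[x]\|_1\le(|z|/t)\|x\|_2^2$. For $f\in\cM_+$, take $x=P_r(f^{1/2})$ and let $r\to0$. This yields $\|P_zf\|_1\le(|z|/t)\|f\|_1$. It follows that
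\begin{equation}\label{mL}
m(t\cL)=\int_{\mathbb R}P_{t(1+i\omega)}\,d\mu(\omega)
\end{equation}
extends to a bounded operator on $L^1$.

We quote two maximal theorems. Both hold for every symmetric Markov semigroup.

\begin{lemma}[Yeadon \cite{Yea}; see {\cite[Section 4]{JX}} for continuous time]\label{L-Y}
For $f\in\cM_+$ there is a projection $e$ such that $\tau(e^\perp)\le C\|f\|_1$ and $e(\cA_tf)e\le1$ for all $t>0$.
\end{lemma}

\begin{lemma}[Junge--Xu {\cite[Section 5]{JX}}]\label{L-JX}
There is an absolute constant $c_2\ge1$ with the following property. For every positive $a\in L^2$ there is a positive $b\in L^2$ such that $\|b\|_2\le c_2\|a\|_2$ and $P_ta\le b$ for all $t>0$.
\end{lemma}

\subsection{Construction of the weight}
Put $c_0=4c_2$. By a \textit{\textbf{weight}} we mean an element $W\in\cM$ such that
\[
W\ge1,\qquad P_tW\le c_0W\quad\text{for all }t>0 .
\]
For $0\ne f\in\cM_+$ and $\sigma>0$, let $\nu_f(\sigma)$ be the infimum of $\tau(e^\perp)$ over all projections $e$ with $e(P_tf)e\le\sigma$ for every $t>0$. Define
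\[
N(f)=\|f\|_1+\sup_{\sigma>0}\sigma\,\nu_f(\sigma).
\]
We have $\nu_f\le1$, and $\nu_f(\sigma)=0$ for $\sigma\ge\|f\|_\infty$. Hence $0<N(f)<\infty$. Also $N(cf)=cN(f)$ for $c>0$.

\begin{proposition}[A weight adapted to the solution]\label{P-weight}
Let $0\ne f\in\cM_+$. There is a weight $W$ such that $\|W-1\|_2^2\le44N(f)$ and
\begin{equation}\label{adapted}
(1+P_sf)^{1/6}\le2W\quad\text{for all }s>0 .
\end{equation}
\end{proposition}

\begin{proof}
For $k\ge0$ choose a projection $e_k$ with $e_k(P_sf)e_k\le4^k$ for all $s$ and $\tau(e_k^\perp)\le2N(f)4^{-k}$. We take $e_k=1$ when $4^k\ge\|f\|_\infty$. Put
\[
q_k=\bigwedge_{j\ge k}e_j,\qquad p_0=q_0,\qquad p_k=q_k-q_{k-1}\quad(k\ge1).
\]
The $p_k$ are orthogonal projections with sum $1$, and only finitely many are nonzero. For $k\ge1$ we have $\tau(p_k)\le\tau(q_{k-1}^\perp)\le11N(f)4^{-k}$.

Since $p_k\le e_k$, we have $\|(P_sf)^{1/2}p_k\|_\infty\le2^k$. So for $x\in L^2$, by the Cauchy--Schwarz inequality,
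\[
\|(P_sf)^{1/2}x\|_2^2\le\Big(\sum_{k\ge0}2^k\|p_kx\|_2\Big)^2\le2\sum_{k\ge0}8^k\|p_kx\|_2^2 .
\]
Hence $1+P_sf\le3\sum_k8^kp_k$. Taking sixth roots, we obtain
\begin{equation}\label{a0}
(1+P_sf)^{1/6}\le2(1+a_0),\qquad a_0:=\sum_{k\ge1}2^{k/2}p_k,\qquad\|a_0\|_2^2\le11N(f).
\end{equation}

We claim that every $a\in\cM_+$ admits $a'\in\cM_+$ with
\[
P_ta\le a'\ \text{ for all }t,\qquad\|a'\|_p\le\tfrac12c_0\|a\|_p\ \text{ for }p=2,\infty .
\]
We may assume $\|a\|_\infty=1$. Let $b$ be given by Lemma~\ref{L-JX}, and let $h(y)=2y/(1+y)$. The function $h$ is operator monotone, and $h(y)\ge y$ on $[0,1]$. Thus $P_ta\le h(P_ta)\le h(b)$. Since $h(y)\le\min(2,2y)$, the element $a'=h(b)$ proves the claim.

Now put $a_{j+1}=a_j'$ and $W=1+\sum_{j\ge0}c_0^{-j}a_j$. The series converges in $\cM$, and
\[
P_tW\le1+\sum_{j\ge0}c_0^{-j}a_{j+1}\le c_0W .
\]
Finally, $W\ge1+a_0$ and $\|W-1\|_2\le2\|a_0\|_2$. The proposition follows from \eqref{a0}.
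\end{proof}

Given a weight $W$ and $0<\delta<1$, we define for rows, and for elements of $L^2$,
\[
\|\xi\|_{(\delta)}=\|W^{-\delta/2}\xi\|_2=\tau\big(W^{-\delta}[\xi]\big)^{1/2}.
\]

\begin{lemma}[Weighted estimates]\label{L-weighted}
Let $W$ be a weight and $0<\delta<1$.
\begin{itemize}
\item[(a)] If $z\neq0$ and $|\arg z|<(1-\delta)\pi/2$, then $P_z$ and $T_z$ have norm at most $c_0^{1/2}$ with respect to $\|\cdot\|_{(\delta)}$.
\item[(b)] For $x\in\cD$ and $r>0$ we have $\|\cL P_rx\|_{(\delta)}\le(c_0/r)^{1/2}\|\partial x\|_{(\delta)}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We treat $T_z$; the proof for $P_z$ is identical. By Assumption~\ref{A}(ii) and the symmetry of $P_t$,
\[
\|W^{1/2}T_t\xi\|_2^2=\tau(W[T_t\xi])\le\tau\big((P_tW)[\xi]\big)\le c_0\|W^{1/2}\xi\|_2^2 .
\]
Taking adjoints on $\cH$ gives $\|W^{-1/2}T_tW^{1/2}\|\le c_0^{1/2}$ for all $t>0$.

Write $z=\rho e^{i\vartheta(1-\delta)}$ with $\rho>0$ and $|\vartheta|<\pi/2$, and consider
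\[
F(w)=W^{-(1-w)/2}\,T_{\rho e^{i\vartheta w}}\,W^{(1-w)/2},\qquad0\le\Re w\le1 .
\]
This function is holomorphic, and it is bounded because $W$ and $W^{-1}$ are bounded. Imaginary powers of $W$ are unitary. On $\Re w=0$ the time $\rho e^{i\vartheta w}$ is positive, so $\|F(w)\|\le c_0^{1/2}$. On $\Re w=1$ we have $\|F(w)\|\le1$. By the three lines theorem $\|F(1-\delta)\|\le c_0^{1/2}$, which is (a).

(b) We have $P_r(W^\delta)\le(P_rW)^\delta\le c_0W^\delta$. For $y\in\cD$, inequality \eqref{revP} therefore gives
\[
\|W^{\delta/2}\partial P_ry\|_2^2\le\frac1{2r}\,\tau\big(W^\delta P_r[y]\big)\le\frac{c_0}{2r}\|W^{\delta/2}y\|_2^2 .
\]
By polarization, $\langle\cL P_rx,y\rangle=\langle\partial x,\partial P_ry\rangle$. Hence
\[
\big|\langle W^{-\delta/2}\cL P_rx,\,W^{\delta/2}y\rangle\big|
\le(c_0/r)^{1/2}\,\|\partial x\|_{(\delta)}\,\|W^{\delta/2}y\|_2 .
\]
Since $W^{\delta/2}\cD$ is dense in $L^2$, (b) follows.
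\end{proof}

\section{Proof of Theorem \ref{T-main}}\label{S-proof}

For $f\in\cM_+$ and $s>0$ we write
\[
v_s=1+P_sf,\qquad\eta_s=v_s^{1/2}.
\]
The first lemma bounds a weighted energy of $\eta_s$ by the mass of $f$.

\begin{lemma}[Dissipation]\label{L-diss}
Let $f\in\cM_+$ and $0<\beta<1$. Then $s\mapsto\eta_s$ is a measurable function with values in $\cD$, and
\[
\int_0^\infty\tau\big(v_s^{-\beta}[\partial\eta_s]\big)\,ds\le\frac1\beta\,\|f\|_1 .
\]
\end{lemma}

\begin{proof}
We first show that for $v\in\cM$ with $v\ge1$, $\eta=v^{1/2}$ and $r>0$,
\begin{align}
\tau\big(\eta(\eta-P_r\eta)\big)&\le\tau\big(v(v-P_rv)\big),\label{d1}\\
\tau\big(v^{-\beta}(P_r[\eta]-[P_r\eta])\big)&\le\frac2\beta\,\tau\big(v^{-\beta}(P_rv-v)\big).\label{d2}
\end{align}
By norm approximation we may assume that $v=\sum_ia_ip_i$, with finitely many orthogonal projections $p_i$ of sum $1$ and numbers $a_i\ge1$. The numbers $k_{ij}=\tau(p_iP_rp_j)$ are nonnegative and symmetric, and $\sum_jk_{ij}=\tau(p_i)$. The two sides of \eqref{d1} are
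\[
\tfrac12\sum_{i,j}k_{ij}(\sqrt{a_i}-\sqrt{a_j})^2
\qquad\text{and}\qquad
\tfrac12\sum_{i,j}k_{ij}(a_i-a_j)^2 ,
\]
so \eqref{d1} holds.

For \eqref{d2}, we add the positive element $(P_r\eta-\eta)^2$ and get
\[
P_r[\eta]-[P_r\eta]\le P_rv-\eta P_r\eta-(P_r\eta)\eta+v .
\]
So the left side of \eqref{d2} is at most $\sum_{i,j}k_{ij}a_i^{-\beta}(\sqrt{a_i}-\sqrt{a_j})^2$. For $0<\rho\le1$ we have $1-\sqrt\rho\le1-\rho\le(1-\rho^\beta)/\beta$. Taking $\rho=a/b$ with $a\le b$, we find
\[
b^{-\beta}(\sqrt b-\sqrt a)^2\le a^{-\beta}(\sqrt b-\sqrt a)^2\le\frac1\beta(a^{-\beta}-b^{-\beta})(b-a).
\]
The left side of \eqref{d2} is therefore at most
\[
\frac1\beta\sum_{i,j}k_{ij}(a_i^{-\beta}-a_j^{-\beta})(a_j-a_i)=\frac2\beta\sum_{i,j}k_{ij}a_i^{-\beta}(a_j-a_i),
\]
which is its right side.

Now take $v=v_s$, which lies in the domain of $\cL$. Dividing \eqref{d1} by $r$ and letting $r\to0$ shows that $\eta_s\in\cD$. The map $s\mapsto v_s$ is bounded in $\cM$ and continuously differentiable in $L^2$ on $(0,\infty)$. By polynomial approximation, $s\mapsto\eta_s$ is continuous in $L^2$. Hence $s\mapsto P_r\eta_s$ is continuous in $\cD$. Since $P_r\eta_s\to\eta_s$ in $\cD$ as $r\to0$, measurability follows.

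Combine \eqref{revP} with \eqref{d2}, divide by $2r$, and let $r\to0$. We obtain
\[
\tau\big(v_s^{-\beta}[\partial\eta_s]\big)\le\frac1\beta\,\tau\Big(v_s^{-\beta}\frac{dv_s}{ds}\Big)
=\frac1{\beta(1-\beta)}\frac d{ds}\tau(v_s^{1-\beta}).
\]
The last equality uses $\frac d{ds}\tau(h(v_s))=\tau(h'(v_s)\frac{dv_s}{ds})$. This holds for polynomials $h$ by the trace property, and for $h\in C^1([1,1+\|f\|_\infty])$ by approximation. Finally,
\[
1\le\tau(v_s^{1-\beta})\le1+(1-\beta)\tau(P_sf)=1+(1-\beta)\|f\|_1 ,
\]
and integration in $s$ completes the proof.
\end{proof}

We now prove \eqref{shape}. We allow complex times in order to reach general multipliers.

\begin{proposition}[Time-space maximal inequality]\label{P-ts}
Let $f\in\cM_+$, and let $W$ be a weight satisfying \eqref{adapted}. Let $n\ge1$ and $\delta=1/(40n)$. There is a positive $Z_n\in L^1$ with
\begin{equation}\label{Zbound}
\tau(W^{-\delta}Z_n)\le Cn^4\|f\|_1
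\end{equation}
such that, for all $t>0$, $|\omega|\le n$ and $|c|=1$,
\begin{equation}\label{ts}
\Re\big(cP_{t(1+i\omega)}f\big)\le3+4\cA_{t/2}f+Z_n .
\end{equation}
\end{proposition}

\begin{proof}
For $s>0$ and $\Re w>0$ define the row
\[
Y_s(w)=\big(P_w\eta_s-\eta_s,\ \sqrt{5ns}\;T_w\partial\eta_s\big)\in L^2\oplus\cH .
\]
It is holomorphic in $w$. Let $\Omega_s$ be the rectangle $\{s/2\le\Re w\le4s,\ |\Im w|\le5ns\}$, and let $dA$ be area measure. Put
\[
X_s=\frac4{\pi s^2}\int_{\Omega_s}[Y_s(w)]\,dA(w),\qquad Z_n=4\int_0^\infty X_s\,\frac{ds}s .
\]
The positive element $X_s\in L^1$ depends continuously on $(s,\eta_s)\in(0,\infty)\times\cD$. It is therefore measurable in $s$.

\smallskip
\noindent\textbf{Step 1: proof of \eqref{Zbound}.}
Let $w\in\Omega_s$. Then $|w|\le7ns$. The arguments of $w$ and of $w-s/4$ have absolute value at most
\[
\arctan(20n)=\frac\pi2-\arctan\frac1{20n}<\frac\pi2-\frac{\pi}{80n}=(1-\delta)\frac\pi2 .
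\]
Since $\eta_s\in\cD$, we may write
\[
P_w\eta_s-\eta_s=-w\int_0^1P_{\rho(w-s/4)}\,\cL P_{\rho s/4}\,\eta_s\,d\rho .
\]
The two parts of Lemma~\ref{L-weighted} give
\[
\|P_w\eta_s-\eta_s\|_{(\delta)}\le7ns\,c_0\int_0^1\Big(\frac{\rho s}4\Big)^{-1/2}d\rho\;\|\partial\eta_s\|_{(\delta)}
=28c_0n\sqrt s\,\|\partial\eta_s\|_{(\delta)} .
\]
Part (a) also gives $\|T_w\partial\eta_s\|_{(\delta)}\le c_0^{1/2}\|\partial\eta_s\|_{(\delta)}$. Hence $\|Y_s(w)\|_{(\delta)}^2\le Cn^2s\|\partial\eta_s\|_{(\delta)}^2$. As $\Omega_s$ has area $35ns^2$, we obtain
\[
\tau(W^{-\delta}X_s)\le Cn^3s\,\tau\big(W^{-\delta}[\partial\eta_s]\big).
\]
By \eqref{adapted} and operator monotonicity, $W^{-\delta}\le2v_s^{-\delta/6}$ for every $s$. Lemma~\ref{L-diss} with $\beta=\delta/6$ now yields
\[
\int_0^\infty\tau(W^{-\delta}X_s)\frac{ds}s\le Cn^3\int_0^\infty\tau\big(v_s^{-\delta/6}[\partial\eta_s]\big)\,ds\le Cn^4\|f\|_1 .
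\]
Because $W$ is bounded, the integral defining $Z_n$ converges in $L^1$, and \eqref{Zbound} follows.

\smallskip
\noindent\textbf{Step 2: proof of \eqref{ts}.}
Let $s\in[t/4,t/2]$ and $z=t(1+i\omega)-s$. Then $s\le\Re z\le3s$ and $|\Im z|\le4ns$. So $|1-e^{-2z}|\le10ns$ by \eqref{theta}. We have
\[
1+P_{t(1+i\omega)}f=P_zv_s=P_z[\eta_s].
\]
Applying \eqref{complex} and then the first two inequalities in \eqref{rows}, we get
\begin{align*}
\Re\big(c(1+P_{t(1+i\omega)}f)\big)
&\le\tfrac12\big([P_z\eta_s]+[P_{\bar z}\eta_s]\big)+5ns\big([T_z\partial\eta_s]+[T_{\bar z}\partial\eta_s]\big)\\
&\le2[\eta_s]+[Y_s(z)]+[Y_s(\bar z)].
\end{align*}
The discs of radius $s/2$ about $z$ and $\bar z$ lie in $\Omega_s$. By the mean value property and the last inequality in \eqref{rows}, both $[Y_s(z)]$ and $[Y_s(\bar z)]$ are at most $X_s$. Therefore
\[
\Re\big(cP_{t(1+i\omega)}f\big)\le3+2P_sf+2X_s .
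\]
Now average over $s\in[t/4,t/2]$. Since
\[
\frac8t\int_{t/4}^{t/2}P_sf\,ds\le4\cA_{t/2}f
\qquad\text{and}\qquad
\frac8t\int_{t/4}^{t/2}X_s\,ds\le4\int_{t/4}^{t/2}X_s\frac{ds}s\le Z_n ,
\]
we arrive at \eqref{ts}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-main}}]
Boundedness on $L^1$ was shown in \eqref{mL}. We normalize $\|\mu\|_*=1$.

\smallskip
\noindent\textbf{Step 1: an estimate involving $N(f)$.}
Let $0\ne f\in\cM_+$ and $R\ge2$. Take $W$ from Proposition~\ref{P-weight} and $Z_1,Z_2,\dots$ from Proposition~\ref{P-ts}. Let $q=\chi_{[1,R]}(W)$. By Chebyshev's inequality,
\[
\tau(q^\perp)\le\frac{\|W-1\|_2^2}{(R-1)^2}\le CR^{-2}N(f).
\]
For $0<\delta<1$ we have $q\le RW^{-\delta}$. So \eqref{Zbound} gives $\tau(qZ_nq)\le CRn^4\|f\|_1$.

Put $b_n=|\mu|(\{n-1\le|\omega|<n\})$. Then $\sum_nb_nn^4\le1$, and hence
\[
Z:=\sum_{n\ge1}b_n\,qZ_nq\qquad\text{satisfies}\qquad\tau(Z)\le CR\|f\|_1 .
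\]
Write $d\mu$ as a unimodular function times $d|\mu|$ in \eqref{mL}, and integrate \eqref{ts}. For all $t>0$ and $|c|=1$ we obtain
\[
q\,\Re\big(c\,m(t\cL)f\big)\,q\le3q+4q(\cA_{t/2}f)q+Z .
\]
Let $e'$ be the projection from Lemma~\ref{L-Y}, and set $e=q\wedge e'\wedge\chi_{[0,1]}(Z)$. Then $e\Re(c\,m(t\cL)f)e\le8$. Taking $c=\pm1,\pm i$, we conclude that
\[
\sup_{t>0}\|e(m(t\cL)f)e\|_\infty\le16,\qquad\tau(e^\perp)\le CR\|f\|_1+CR^{-2}N(f).
\]
Apply this to $16f/\sigma$. For every $\sigma>0$ we get a projection $e$ with
\begin{equation}\label{key}
\sup_{t>0}\|e(m(t\cL)f)e\|_\infty\le\sigma,\qquad
\sigma\,\tau(e^\perp)\le C_1\big(R\|f\|_1+R^{-2}N(f)\big),
\end{equation}
where $C_1$ is an absolute constant.

\smallskip
\noindent\textbf{Step 2: absorption.}
For $\mu=\delta_0$ we have $m(t\cL)=P_t$, and \eqref{key} gives
\[
N(f)\le(1+C_1R)\|f\|_1+C_1R^{-2}N(f).
\]
Fix $R\ge2$ with $C_1R^{-2}\le1/2$. Since $N(f)$ is finite, it follows that $N(f)\le C\|f\|_1$. Inserting this in \eqref{key} proves the weak type estimate for $f\in\cM_+$ and every $\mu$.

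\smallskip
\noindent\textbf{Step 3: integrable data.}
Let $f\in L^1$ be positive. By spectral calculus, $f=\sum_{j\ge0}f_j$ with $f_j\in\cM_+$ and $\|f_j\|_1\le4^{-j}\|f\|_1$. Let $e_j$ be the projection given by Step~2 for $f_j$ at the level $2^{-j-1}\sigma$, and put $e=\bigwedge_je_j$. Then $\tau(e^\perp)\le C\|f\|_1/\sigma$. The series $\sum_je(m(t\cL)f_j)e$ converges in $L^1$ to $e(m(t\cL)f)e$, and it converges in $\cM$ to an element of norm at most $\sigma$. A general $f\in L^1$ is a combination of four positive elements of norm at most $\|f\|_1$. This proves (1).

\smallskip
\noindent\textbf{Step 4: convergence.}
Let $f\in L^1$ and $\varepsilon>0$. By Assumption~\ref{A}(i), for each $j\ge1$ we can write $f=g_j+h_j$, where $g_j$ is a finite sum of eigenvectors of $\cL$ in $\cM$ and $\|h_j\|_1\le4^{-j}\varepsilon$. As $m$ is continuous, $\|m(t\cL)g_j-m(0)g_j\|_\infty\to0$ when $t\to0$.

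By (1), and by Chebyshev's inequality for $|h_j|$, there is a projection $e_j$ with
\[
\tau(e_j^\perp)\le C2^{-j}\varepsilon,\qquad\|e_jh_je_j\|_\infty\le2^{-j},\qquad\sup_t\|e_j(m(t\cL)h_j)e_j\|_\infty\le2^{-j}.
\]
Put $e=\bigwedge_je_j$. Then $\tau(e^\perp)\le C\varepsilon$. Since $|m(0)|\le1$, we have for every $j$
\[
\limsup_{t\to0}\big\|e\big(m(t\cL)f-m(0)f\big)e\big\|_\infty\le2^{1-j}.
\]
Letting $j\to\infty$ proves (2).
\end{proof}

\section{Examples}\label{S-ex}

\subsection{Groups acting on trees}

\begin{example}\label{E-tree}
Let a countable group $G$ act by automorphisms on a tree with countable vertex set $V$ and graph distance $\varrho$. Fix $o\in V$ and put $\psi(g)=\varrho(o,go)$. On $\VN(G)$, with its canonical trace, define
\[
P_t\lambda_g=e^{-t\psi(g)}\lambda_g .
\]
We do not assume that the tree is locally finite or that the action is proper.
\end{example}

\begin{lemma}\label{L-tree}
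The maps of Example~\ref{E-tree} form a symmetric Markov semigroup satisfying Assumption~\ref{A}.
\end{lemma}

\begin{proof}
For $r,a\in V$, let $(r,a]$ be the set of vertices other than $r$ on the geodesic from $r$ to $a$. For all $r,a,b\in V$ we have
\begin{equation}\label{tree}
e^{-t\varrho(a,b)}=e^{-t\varrho(r,a)}e^{-t\varrho(r,b)}+(1-e^{-2t})\sum_{v\in(r,a]\cap(r,b]}e^{-t\varrho(v,a)}e^{-t\varrho(v,b)}.
\end{equation}
Indeed, suppose that $(r,a]\cap(r,b]$ has $k$ elements. Then $\varrho(a,b)=\varrho(r,a)+\varrho(r,b)-2k$, and \eqref{tree} reduces to
\begin{equation}\label{geom}
e^{2tk}=1+(1-e^{-2t})\sum_{l=1}^ke^{2tl}.
\end{equation}

Write $\bar g=g^{-1}o$, so that $\psi(g)=\varrho(o,\bar g)$ and $\psi(gh^{-1})=\varrho(\bar g,\bar h)$. By \eqref{tree}, the function $e^{-t\psi}$ is positive definite. Hence $\{P_t\}$ is a symmetric Markov semigroup, and $\cL\lambda_g=\psi(g)\lambda_g$. This gives (i).

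Take $I=V\setminus\{o\}$. For $x=\sum_gx_g\lambda_g$ and $v\in I$, put
\[
(\partial x)_v=\sum_{g:\ v\in(o,\bar g]}x_g\lambda_g,\qquad
T^v_tx=\sum_ge^{-t\varrho(v,\bar g)}x_g\lambda_g ,
\]
and let $(T_t\xi)_v=T_t^v\xi_v$. Then $\{T_t\}$ is a strongly continuous semigroup of self-adjoint contractions on $\cH$. Since $(o,\bar g]$ has $\psi(g)$ elements, $\|\partial x\|_2=\|\cL^{1/2}x\|_2$.

By continuity it suffices to check (ii) and (iii) on finite sums. Put $a=\bar g$ and $b=\bar h$ in \eqref{tree}, multiply by $x_g\overline{x_h}\lambda_{gh^{-1}}$, and sum over $g$ and $h$. The left side becomes $P_t[x]$, and the right side becomes a sum of positive terms. For $r=o$ the resulting identity is (iii). For $r=v$, keeping only the first term gives $[T_t^vx]\le P_t[x]$. Applying this to $x=\xi_v$ and summing over $v$ gives the first inequality in (ii). The second follows from
\[
(\partial P_tx)_v=e^{-t\varrho(o,v)}(T_t\partial x)_v\qquad\text{and}\qquad\varrho(o,v)\ge1 .\qedhere
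\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-free}}]
Let $\bF_d$ act on its Cayley tree, with $o$ the identity. Then $\psi(g)=|g|$, so (1) and (2) follow from Lemma~\ref{L-tree} and Theorem~\ref{T-main}.

For (3), let $m(y)=(1-y)_+^\alpha$. Choose a smooth function $\chi$ that vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. The function $\phi(y)=\chi(y)e^y(1-y)_+^\alpha$ has compact support and is smooth except for a singularity of order $\alpha$ at $y=1$. Hence $|\hat\phi(\omega)|\le C_\alpha(1+|\omega|)^{-1-\alpha}$. By Fourier inversion, $m(y)=e^{-y}\phi(y)$ has on $[0,\infty)$ the form required in Theorem~\ref{T-main}, and $\|\mu\|_*<\infty$ when $\alpha>4$. The Riesz means are the operators $m(\cL/r)$, and $m(0)=1$.
\end{proof}

\begin{example}[amalgams and HNN extensions]\label{E-amalgam}
An amalgamated free product $G_1*_HG_2$ of countable groups acts on the barycentric subdivision of its Bass--Serre tree \cite{Ser}. Let $o$ be the midpoint of the base edge. Then $\psi(g)$ is twice the number of syllables in the normal form of $g$. So Theorem~\ref{T-main} applies to the semigroup of the syllable length, whatever the factors are. In the same way it applies to HNN extensions, such as the Baumslag--Solitar groups, with $\psi(g)$ the number of stable letters in a reduced form of $g$.
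\end{example}

\subsection{The free Ornstein--Uhlenbeck semigroup}

\begin{example}\label{E-OU}
Let $\cM$ be generated by a finite or countable free family $(s_i)_{i\in J}$ of standard semicircular variables. We recall the following facts from \cite{Bia,BKS}. The Wick products $w_a\in\cM$, indexed by the finite words $a$ in the alphabet $J$, form an orthonormal basis of $L^2$. The formula $P_tw_a=e^{-t|a|}w_a$ defines a symmetric Markov semigroup. Let $a_k$ be the word $a$ with its last $k$ letters removed, and let $\tilde a$ be $a$ read backwards. Then
\begin{equation}\label{wick}
w_aw_b^*=\sum_{k=0}^{\ell}w_{a_k\widetilde{b_k}},
\end{equation}
where $\ell$ is the length of the longest common suffix of $a$ and $b$.
\end{example}

\begin{lemma}
The semigroup of Example~\ref{E-OU} satisfies Assumption~\ref{A}.
\end{lemma}

\begin{proof}
Condition (i) is clear. Let $I$ be the set of nonempty words. Put $(\partial w_a)_v=w_{a_{|v|}}$ if $v$ is a suffix of $a$, and $(\partial w_a)_v=0$ otherwise. The rows $\partial w_a$ are orthogonal and $\|\partial w_a\|_2^2=|a|$. Thus $\|\partial x\|_2=\|\cL^{1/2}x\|_2$.

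Let $T_t$ act as $P_t$ in each coordinate. The first inequality in (ii) is then the Schwarz inequality. The second holds because $(\partial P_tx)_v=e^{-t|v|}(T_t\partial x)_v$.

For (iii) it suffices to show that
\[
P_t(w_aw_b^*)=e^{-t(|a|+|b|)}\Big(w_aw_b^*+(1-e^{-2t})\sum_{l=1}^{\ell}e^{2tl}\,w_{a_l}w_{b_l}^*\Big).
\]
The $k$th term of \eqref{wick} has length $|a|+|b|-2k$, and it occurs in the expansion of $w_{a_l}w_{b_l}^*$ exactly when $l\le k$. Its coefficients on the two sides therefore agree by \eqref{geom}.
\end{proof}

Consequently, the free Ornstein--Uhlenbeck semigroup is of weak type $(1,1)$ with a constant independent of the number of variables, and it converges b.a.u.\ to every initial datum in $L^1$.

\end{document}
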